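\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools, enumerate, hyperref}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}

\newcommand{\MLS}{{\rm MLS}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\loc}{\mathrm{loc}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Magnetic MLS rigidity in higher dimensions]{Marked length spectrum rigidity for almost every \\ Anosov magnetic system in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g$ be any Riemannian metric on a closed manifold of dimension at least three. We prove that for almost every magnetic form $\sigma$ whose flow is Anosov, the marked length spectrum determines $(g,\sigma)$ among all Anosov magnetic systems. This holds both for Baire category and for Gaussian measures, in every cohomology class. It answers a question of Assenza, de Simoi, Marshall Reber, and Terek outside a negligible set of magnetic forms, without their assumptions on the volume and the cohomology class.
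\end{abstract}
\maketitle

\section{Introduction} \label{sec:intro}

Let $M$ be a closed, connected manifold of dimension $n$. A Riemannian metric $g$ and a closed $2$-form $\sigma$ on $M$, both smooth, make up a \emph{magnetic system}. Its \emph{magnetic geodesics} are the unit speed solutions of
\[ \frac{{\rm D}\dot\gamma}{\dd t} = Y(\dot\gamma), \qquad \text{where } g(Y(v),\cdot) = \sigma(v,\cdot). \]
They define a flow $\varphi^t$ on the unit tangent bundle $S_gM$, and the system is called \emph{Anosov} when this flow is. In that case each non-trivial free homotopy class contains exactly one closed magnetic geodesic. Recording its length gives the \emph{marked length spectrum} $\MLS(g,\sigma)$.

For $\sigma = 0$ and negative curvature, Burns and Katok \cite{BK} conjectured that the marked length spectrum determines the metric. On surfaces this was proved by Croke \cite{Cro} and Otal \cite{Ota}, and then for all Anosov metrics by Guillarmou, Lefeuvre, and Paternain \cite{GLP}. Assenza, de Simoi, Marshall Reber, and Terek \cite{ADMT} showed that an Anosov magnetic system on a surface is determined by its marked length spectrum together with its area and the class $[\sigma]$. They asked whether the metric is still determined in higher dimensions.

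\begin{question}[{\cite[Question 1.7]{ADMT}}] \label{question}
Suppose two Anosov magnetic systems on a closed, connected, oriented manifold have equal marked length spectra, equal volumes, and cohomologous magnetic forms. Are the two metrics isometric?
\end{question}

For $n \geq 3$, the classical results in the Riemannian case require the two metrics to be conformal \cite{Kat} or close to each other \cite{GL}, or one of them to be locally symmetric \cite{BCG, Ham}. Beaufort, Mu\~noz-Thon, and Richardson \cite{BMR} proved conformal and local theorems for exact magnetic systems, with the length replaced by the action. As they explain, the length is harder to work with: magnetic geodesics do not minimize it, and its linearization is not an X-ray transform. On surfaces, \cite{ADMT} gets around this with a theorem of Gogolev and Rodriguez Hertz \cite{GRH1}, which makes the conjugacy between the flows smooth. The higher dimensional counterpart \cite{GRH2} of that theorem concerns bunched contact flows, and magnetic flows are in general neither bunched nor contact.

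We answer Question~\ref{question} for every metric and almost every magnetic form, in the following sense. Let $\Omega^1(M)$ be the Fr\'echet space of smooth $1$-forms.

\begin{defn} \label{def:negligible}
A set $\mathcal N \subset \Omega^1(M)$ is \emph{negligible} if for every dense linear subspace $\mathcal D \subset \Omega^1(M)$ there are countably many closed sets $\mathcal N_i$ covering $\mathcal N$, and finite dimensional subspaces $L_i \subset \mathcal D$, such that $\mathcal N_i$ meets every translate of $L_i$ in a set of Lebesgue measure zero.
\end{defn}

A countable union of negligible sets is negligible. A negligible set is meager in $\Omega^1(M)$, and also in every Fr\'echet space that embeds continuously and densely in $\Omega^1(M)$. It is null for every Gaussian measure of full support, as one sees by taking $\mathcal D$ to be the Cameron--Martin space and applying Fubini's theorem.

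\begin{thm} \label{thm:main1}
Let $(g,\sigma_0)$ be any magnetic system on a closed, connected manifold $M$ of dimension $n \geq 3$. There is a negligible set $\mathcal N \subset \Omega^1(M)$ with the following property. Let $\sigma = \sigma_0 + \dd\theta$ with $\theta \notin \mathcal N$. If $(g,\sigma)$ and $(g',\sigma')$ are Anosov magnetic systems on $M$ and
\[ \MLS(g,\sigma) = \MLS(g',\sigma'), \]
then $f^*g' = g$ and $f^*\sigma' = \sigma$ for a diffeomorphism $f$ homotopic to the identity.
\end{thm}

The theorem is global, since the second system is only assumed to be Anosov. It has no hypothesis on curvature, bunching, or injectivity of an X-ray transform. Equality of the volumes and of the cohomology classes is part of the conclusion.

Equal marked length spectra give a \emph{conjugacy}, by which we mean a homeomorphism intertwining the two flows without changing time (Lemma~\ref{lem:conjugacy}). Theorem~\ref{thm:main1} therefore reduces to a statement about flows.

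\begin{thm} \label{thm:main2}
For $(g,\sigma_0)$ as above, there is a negligible set $\mathcal N$ with the following property. Let $\sigma = \sigma_0 + \dd\theta$ with $\theta \notin \mathcal N$, and suppose $(g,\sigma)$ is Anosov. Let $h$ be a conjugacy from its flow to the flow of an Anosov magnetic system $(g',\sigma')$ on a closed manifold $M'$. Then $h = \dd f \circ \varphi^{t_0}$, where $t_0 \in \R$ and $f : M \to M'$ is a diffeomorphism with $f^*g' = g$ and $f^*\sigma' = \sigma$.
\end{thm}

The first half of the proof shows that $h$ is smooth. This needs only an explicit condition on the $3$-jets of the flow along closed orbits, which we call \emph{nondegeneracy} (Definition~\ref{def:nondeg}). Let $\omega$ and $\omega'$ be the twisted symplectic forms of the two systems, restricted to the unit tangent bundles.

\begin{thm} \label{thm:smooth}
Let $h$ be a conjugacy between two Anosov magnetic flows, the first of which is nondegenerate. Then $h$ is a smooth diffeomorphism, and $h^*\omega' = c\,\omega$ for a constant $c \neq 0$.
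\end{thm}

To prove Theorem~\ref{thm:smooth}, we expand the temporal distance function to all orders at a closed orbit. The magnetic field creates secular terms in this expansion, and their coefficients are the linearizing coordinates on the stable and unstable leaves. Hence $h$ is smooth on these two leaves, and an interpolation argument spreads the smoothness everywhere. The idea of reading multipliers from such secular terms, and then comparing Jacobians, comes from the three dimensional argument in \cite{GRH1}. Our coefficients $\kappa_i$ generalize the longitudinal cocycle of Foulon and Hasselblatt \cite{FH}. The interpolation step is related to de la Llave's bootstrap of regularity \cite{dlL}.

In the second half, we have one flow and two sphere fibrations, over $M$ and over $M'$. If the flow carries each vertical space of the first fibration onto a vertical space of the second, then for $n \geq 3$ the conjugacy comes from an isometry. Otherwise, there are high frequency perturbations of $\sigma$ that no perturbation of $(g',\sigma')$ can imitate, up to finitely many parameters. A dimension count then shows that $\theta$ lies in a negligible set. The analytic tools here are those that Guillarmou and Lefeuvre \cite{Gui, GL} used for local rigidity. We apply them at a hypothetical counterexample rather than at the identity.

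Since the metric is never perturbed, Theorem~\ref{thm:main1} applies to every Anosov metric, whether or not the Burns--Katok conjecture is known for it.

\begin{cor} \label{cor:main}
Let $g$ be an Anosov metric on a closed, connected manifold of dimension at least three. For all sufficiently $C^2$-small $1$-forms $\theta$ outside a negligible set, $\MLS(g,\dd\theta)$ determines $g$ up to isometry among all Anosov magnetic systems. No knowledge of $\theta$ is required.
\end{cor}

We do not settle Question~\ref{question} for every system. In particular, geodesic flows are degenerate in our sense, so we obtain no new case of the Burns--Katok conjecture itself. Section~\ref{sec:examples} shows that without a volume assumption, some exceptional set is unavoidable.

\section{Preliminaries} \label{sec:prelim}

Throughout, $m \coloneqq n-1$. Let $(g,\sigma)$ be a magnetic system, let $\pi : N \coloneqq S_gM \to M$ be the projection, and set
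\[ \alpha_v \coloneqq g(v, \dd\pi(\cdot)), \qquad \omega \coloneqq -\dd\alpha + \pi^*\sigma. \]
The generator $X$ of the flow is characterized by $\iota_X\omega = 0$ and $\alpha(X) = 1$. The flow preserves the volume form $\alpha \wedge \omega^m$, and $\omega$ induces an invariant symplectic form on $E \coloneqq TN/\R X$. We use the same letter for a subbundle of $TN$ and for its image in $E$.

The vertical bundle $V \coloneqq \ker \dd\pi$ is Lagrangian in $E$. Identifying $V(v)$ with $v^\perp$, every vertical vector field $U$ satisfies $\dd\pi[X,U] = -U$. Consequently
\begin{equation} \label{eqn:twist}
V \oplus [X,V] = \ker\alpha, \qquad \omega(U,[X,U]) = |U|^2.
\end{equation}
Put $V_t(v) \coloneqq \dd\varphi^{-t}V(\varphi^tv) \subset E_v$. By \eqref{eqn:twist}, this path of Lagrangian subspaces has definite velocity, so it meets a fixed Lagrangian non-trivially only at a discrete set of times.

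From now on the system is Anosov, with splitting $TN = E^s \oplus \R X \oplus E^u$ and strong foliations $W^s$ and $W^u$. The flow is transitive, since it preserves volume. Let $\lambda$ be the invariant H\"older $1$-form with kernel $E^s \oplus E^u$ and $\lambda(X) = 1$. By a theorem of Paternain \cite{Pat}, the weak bundles are transverse to the fibers and there are no conjugate points. In $E$, this reads
\begin{equation} \label{eqn:transverse}
V \cap E^s = V \cap E^u = 0, \qquad V_t \cap V = 0 \quad \text{for } t \neq 0.
\end{equation}
It follows that $V_t$ converges uniformly to $E^s$ as $t \to \infty$, and to $E^u$ as $t \to -\infty$.

The next lemma is classical for geodesic flows.

\begin{lem} \label{lem:conjugacy}
If $M$ carries an Anosov magnetic system, then its universal cover $\widetilde M$ is contractible. If two Anosov magnetic systems on $M$ have the same marked length spectrum, then there is a conjugacy between their flows which has a $\pi_1(M)$-equivariant lift to the unit tangent bundles of $\widetilde M$.
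\end{lem}

\begin{proof}
By \cite[Theorem B]{BP}, the lift of $\sigma$ has a primitive of supremum norm less than one. The lifted magnetic geodesics are therefore the geodesics of a Randers metric which is bi-Lipschitz to $g$. This metric is complete and has no conjugate points. Hence $\widetilde M$ is diffeomorphic to $\R^n$, any two points are joined by a unique magnetic geodesic, and these curves are uniform quasi-geodesics.

By \eqref{eqn:transverse}, each lifted weak stable leaf projects to $\widetilde M$ by a bi-Lipschitz diffeomorphism. On such a leaf the flow contracts areas exponentially. A loop thus sweeps out, in forward time, an area bounded by a constant times its length, while the area of any spanning disk tends to zero. So $\widetilde M$ satisfies a linear isoperimetric inequality, and it is Gromov hyperbolic \cite[III.H.2]{BH}.

Every pair of distinct boundary points is joined by an orbit, obtained as a limit of segments. This orbit is unique. Indeed, by \eqref{eqn:transverse} the angular component of the inverse of the magnetic exponential map has exponentially small derivative far from the base point. So distinct rays from one point do not stay at bounded distance, and two orbits with the same forward endpoint lie on the same weak stable leaf. If they also stay at bounded distance in the past, contraction along this leaf forces them to coincide.

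Both lifted orbit spaces are now equivariantly identified with the space of pairs of distinct boundary points. Gromov's averaging argument \cite{Gro} gives an equivariant orbit equivalence. Corresponding closed orbits have equal periods, so Livshits' theorem turns it into a conjugacy by sliding along orbits \cite[Theorem 19.2.9]{KH}.
\end{proof}

We next recall Guillarmou's operator. Using $\omega$, we identify $E$ with the annihilator of $X$ in $T^*N$. Then $V$ corresponds to the covectors annihilating both $X$ and the fibers. We write $\pi_*$ for integration over the fibers.

\begin{lem}[{\cite{DZ, Gui, MR}}] \label{lem:Pi}
There is a continuous operator $\Pi : C^\infty(N) \to \mathcal D'(N)$, depending only on the flow, such that $\Pi X = 0$ and
\begin{equation} \label{eqn:WF}
{\rm WF}'(\Pi) \subset \{(\dd\varphi^t\xi,\xi) : \xi \in E,\ t \in \R\} \cup (E^s \times E^u) \cup (E^u \times E^s).
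\end{equation}
For $a_1,a_2 \in C^\infty(N)$, the operator $\pi_*a_1\Pi$ is continuous from $C^\infty(N)$ to $C^\infty(M)$. Moreover, $\pi_*a_1\Pi a_2\pi^*$ is a classical pseudodifferential operator of order $-1$, with principal symbol
\begin{equation} \label{eqn:symbol}
\frac{2\pi}{|\xi|}\int_{S_xM \cap \ker\xi} a_1(v)a_2(v)\,\dd v.
\end{equation}
\end{lem}

\begin{proof}
We recall the argument, since we need it with weights. The operator $\Pi$ is the sum of the holomorphic parts at zero of the forward and backward resolvents of $X$, and \eqref{eqn:WF} comes from \cite[Proposition 3.3]{DZ}. More precisely, if $\chi \in C_c^\infty(\R)$ equals one near zero, then $\Pi - \int\chi(t)(\varphi^t)^*\dd t$ satisfies \eqref{eqn:WF} with $t$ bounded away from zero. By \eqref{eqn:transverse}, this difference contributes a smoothing operator to $\pi_*a_1\Pi a_2\pi^*$. For $\chi$ of small support, the remaining term is a weighted average over short arcs. It is pseudodifferential with symbol \eqref{eqn:symbol} by \cite[Section 4 and Appendix B]{DPSU}.

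Finally, ${\rm WF}(\Pi u) \subset E^s \cup E^u$ for smooth $u$. So $\pi_*a_1\Pi u$ is smooth by \eqref{eqn:transverse}, and continuity follows from the closed graph theorem.
\end{proof}

\begin{lem} \label{lem:vector}
There is a constant $C$ such that every smooth vector field $Z$ on $N$ satisfies $\|Z\|_{L^2} \leq C(\|[X,Z]\|_{C^1} + \|Z\|_{H^{-1}})$.
\end{lem}

\begin{proof}
The stable and unstable components of $Z$ are exponentially convergent integrals of those of $[X,Z]$ along half orbits. The remaining component solves $X\lambda(Z) = \lambda([X,Z])$. By Livshits' theorem, its oscillation is bounded by a H\"older norm of the right hand side. Hence $\|Z - aX\|_{C^0} \leq C\|[X,Z]\|_{C^1}$ for some $a \in \R$, and $|a| \leq C(\|Z\|_{H^{-1}} + \|Z-aX\|_{C^0})$.
\end{proof}

\begin{lem} \label{lem:submersion}
Let $\Psi$ be a map from an open subset of $\Omega^1(M)$ to $\R^l$ which is $C^1$ with respect to some $C^k$ norm. If $S \subset \R^l$ is closed and has measure zero, then the set of $\theta$ such that $\Psi(\theta) \in S$ and $\dd_\theta\Psi$ is onto is negligible.
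\end{lem}

\begin{proof}
Given such a $\theta$ and a dense subspace $\mathcal D$, choose $L \subset \mathcal D$ on which $\dd_\theta\Psi$ is an isomorphism. On a closed neighborhood of $\theta$, the restriction of $\Psi$ to each translate of $L$ is a local diffeomorphism, so the preimage of $S$ is null there. Countably many such neighborhoods suffice.
\end{proof}

Finally, we define nondegeneracy. Let $o \in N$ be periodic with least period $T$, and put $F \coloneqq \varphi^T$. Choose coordinates $(x,y,t) \in \R^m \times \R^m \times \R$ centered at $o$ in which $X = \partial_t$, the $x$-axis is $W^s_\loc(o)$, and the $y$-axis is $W^u_\loc(o)$. Then
\begin{equation} \label{eqn:F}
F(x,y,t) = (P(x,y),\, t + \tau(x,y)),
\end{equation}
where $P$ is the Poincar\'e map and $\tau$ vanishes on both axes. The \emph{multipliers} $\mu_1,\dots,\mu_m \in \C$ are the eigenvalues of $\dd F$ on $E^s_o$. As $\omega$ is invariant, they are also the eigenvalues of $\dd F^{-1}$ on $E^u_o$. We call them \emph{independent} if $\mu_1^{k_1}\cdots\mu_m^{k_m} \neq 1$ for all non-zero $k \in \Z^m$.

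Suppose they are independent. Choose complex eigenvectors with $\dd F s_i = \mu_is_i$ and $\dd F u_i = \mu_i^{-1}u_i$, and define
\begin{equation} \label{eqn:kappa}
\kappa_i \coloneqq \dd^2\tau(s_i,u_i) = \lambda(\dd^2F(s_i,u_i)).
\end{equation}
The last expression can be computed in any chart. Indeed, a change of chart adds to $\dd^2F(s_i,u_i)$ a vector in the image of ${\rm Id} - \dd F$, and $\lambda$ annihilates this image. By independence, $P$ has no resonant quadratic terms. Its Poincar\'e--Dulac normal form, in complex formal coordinates dual to the $s_i$ and $u_i$, has $x_i$-component
\begin{equation} \label{eqn:normal}
\mu_ix_i\Big(1 + \sum_j b_{ij}x_jy_j\Big) + O(4).
\end{equation}
The numbers $\kappa_i$ and $b_{ij}$ are well defined up to rescaling the eigenvectors.

\begin{defn} \label{def:nondeg}
An Anosov magnetic system is \emph{nondegenerate} if, at every closed orbit, the multipliers are independent, $\kappa_i \neq 0$ for all $i$, and $b_{ij} \neq 0$ for all $i \neq j$.
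\end{defn}

\section{Proof of Theorem~\ref{thm:smooth}} \label{sec:smooth}

Keep the notation of \eqref{eqn:F}. For $a \in W^s_\loc(o)$ and $b \in W^u_\loc(o)$ close to $o$, the \emph{temporal distance} $\Delta(a,b)$ is the unique small time for which $\varphi^{\Delta(a,b)}(W^s_\loc(b))$ meets $W^u_\loc(a)$. Conjugacies preserve it.

Let $\Lambda$ be the set of products of one or more multipliers, with repetition allowed. A sequence $(w_j)_{j \geq 0}$ in a complex Fr\'echet space has an \emph{expansion of order $K$} if there is a finite sum
\[ \sum_{\rho \in \Lambda,\ k \geq 0} j^k\rho^j\,c_{\rho,k} \]
which differs from $w_j$ by $O(e^{-K'j})$ in every seminorm, for every $K' < K$. Equivalently, $\sum z^jw_j$ continues meromorphically to $|z| < e^K$, with poles only at points $1/\rho$ with $\rho \in \Lambda$. If this holds for all $K$, then the coefficients $c_{\rho,k}$ are determined by the sequence.

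When the multipliers are independent, Sternberg's theorem \cite{Ste} provides smooth complex linearizing coordinates $\xi_i$ on $W^s_\loc(o)$ and $\eta_i$ on $W^u_\loc(o)$, with
\[ \xi_i \circ F = \mu_i\xi_i, \qquad \eta_i \circ F^{-1} = \mu_i\eta_i, \qquad \dd\xi_i(s_i) = \dd\eta_i(u_i) = 1. \]
Every smooth solution of $\eta \circ F^{-1} = \mu_i\eta$ is a multiple of $\eta_i$. This is true formally by independence, and flat solutions vanish by iteration.

\begin{lem} \label{lem:expansion}
At any closed orbit of an Anosov magnetic flow, the sequence $\Delta(F^ja,b)$ has expansions of all orders. If the multipliers are independent, then the coefficient of $j\mu_i^j$ is $\kappa_i\,\xi_i(a)\,\eta_i(b)$.
\end{lem}

\begin{proof}
Write $F^{-1}(x,y,t) = (\mathsf x(x,y), \mathsf y(x,y), t + \mathsf t(x,y))$ and $G \coloneqq \mathsf y(0,\cdot)$. Choose a small closed ball $D$, for an adapted norm, on which $G$ is a contraction. The local unstable leaf of $F^ja$ is the graph of a smooth map $w_j = (x_j,t_j) : D \to \R^m \times \R$. These maps are bounded in every $C^l$ norm and tend to zero exponentially in $C^0$. By interpolation, there is $\epsilon > 0$ such that $w_j = O(e^{-\epsilon j})$ in every $C^l$ norm. We may assume that $G^j = O(e^{-\epsilon j})$ in every $C^l$ norm as well.

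Invariance of the unstable foliation gives
\[ \mathsf x(x_{j+1},y) = x_j(\mathsf y(x_{j+1},y)), \qquad t_{j+1} + \mathsf t(x_{j+1},y) = t_j(\mathsf y(x_{j+1},y)). \]
Separating the linear terms, we get
\begin{equation} \label{eqn:recurrence}
x_{j+1} = \mathcal Lx_j + r_j, \qquad t_{j+1} = \mathcal Kt_j - \partial_x\mathsf t(0,\cdot)\,x_{j+1} + r_j',
\end{equation}
where $\mathcal Lx \coloneqq \partial_x\mathsf x(0,\cdot)^{-1}(x \circ G)$ and $\mathcal Kt \coloneqq t \circ G$. By Taylor's formula, for any $K$ the remainders $r_j$ and $r_j'$ agree up to $O(e^{-Kj})$ with finite sums of continuous multilinear expressions of degree at least two in $w_j, w_{j+1} \in C^\infty(D)$.

We claim that $(1-z\mathcal L)^{-1}$ and $(1-z\mathcal K)^{-1}$ continue meromorphically to $\C$. Both $\mathcal L$ and $\mathcal K$ preserve the space of functions vanishing to order $p$ at the origin. On this space their $j$-th powers are $O(C_0^je^{-\epsilon pj})$ from $C^{l+p}$ to $C^l$, where $C_0$ does not depend on $l$ or $p$. So there the Neumann series converge on a disk whose radius tends to infinity with $p$. The quotient is the finite dimensional space of jets, on which both operators are triangular with respect to the degree. Their eigenvalues on it are $\mu_i\mu^k$ for $\mathcal L$ and $\mu^k$ for $\mathcal K$, with $k \in \Z_{\geq 0}^m$. This proves the claim and locates the poles.

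Suppose $(w_j)$ has an expansion of order $K \geq \epsilon$. Then $(r_j)$ and $(r'_j)$ have expansions of order $K + \epsilon$, with exponents $\rho$ in $\Lambda\cdot\Lambda$. Solving \eqref{eqn:recurrence} for the generating functions shows that $(w_j)$ has an expansion of order $K + \epsilon$. There is no pole at $z = 1$, because $w_j \to 0$. By induction, $(w_j)$ has expansions of all orders.

Write $W^s_\loc(b)$ as a graph $x \mapsto (x, \mathsf y_b(x), \mathsf t_b(x))$, with $\mathsf y_b(0) = b$ and $\mathsf t_b(0) = 0$. Then $\Delta(F^ja,b) = t_j(y) - \mathsf t_b(x)$, where $x = x_j(y)$ and $y = \mathsf y_b(x)$. Hence
\begin{equation} \label{eqn:Delta}
\Delta(F^ja,b) = t_j(b) - \dd_0\mathsf t_b(x_j(b)) + r_j'',
\end{equation}
where $r_j''$ has the same structure as $r_j$. This proves the first statement.

Now assume independence. Then $\mu_i \notin \Lambda\cdot\Lambda$, so the remainders contain no term with exponent $\mu_i$. Also, $\mu_i$ is a simple eigenvalue on jets for both $\mathcal L$ and $\mathcal K$. The terms with exponent $\mu_i$ therefore have the form $\mu_i^jx^*$ in $x_j$, and $\mu_i^j(jt^* + t^{**})$ in $t_j$. Since $x_j(0) = F^ja$, linearizing on $W^s_\loc(o)$ gives $x^*(0) = \xi_i(a)s_i$. Comparing coefficients in \eqref{eqn:recurrence}, we find
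\[ t^* \circ G = \mu_it^*, \qquad \mu_i(t^* + t^{**}) = t^{**} \circ G - \mu_i\,\partial_x\mathsf t(0,\cdot)\,x^*. \]
By the first equation, $t^*$ is a multiple of $\eta_i$. Differentiate the second at the origin along $u_i$. The terms in $t^{**}$ cancel, because $\dd G u_i = \mu_iu_i$. Since $\mathsf t = -\tau \circ P^{-1}$ vanishes to second order at the origin, what remains is $\dd t^*(u_i) = \kappa_i\xi_i(a)$. Thus $t^* = \kappa_i\xi_i(a)\eta_i$, and \eqref{eqn:Delta} finishes the proof.
\end{proof}

The next lemma takes the place of a bunching assumption.

\begin{lem} \label{lem:oneleaf}
Let $h$ be a conjugacy between smooth transitive Anosov flows. If $h$ is smooth on $W^u_\loc(o)$ and on $W^s_\loc(o)$ for one periodic point $o$, then $h$ is smooth.
\end{lem}

\begin{proof}
Recall that $h$ is $\beta$-H\"older for some $\beta \in (0,1)$. Use adapted metrics. Let $h_v$ be the restriction of $h$ to a ball of small fixed radius about $v$ in $W^u(v)$, read in the exponential charts of the leaves. Then
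\[ h_{\varphi^1v} = H_v \circ h_v \circ G_v, \]
where $G_v$ represents $\varphi^{-1}$ and $H_v$ represents the time one map of the second flow. These maps are bounded in every $C^k$ norm, uniformly in $v$. Fix constants with $\|\dd G_v\| \leq \nu < 1$ and $\|\dd H_v\| \leq C_1$.

Suppose $h_v$ is smooth, and put $a_v \coloneqq \|\dd^kh_v\|_{C^0}$. Interpolation with the uniform $C^\beta$ bound gives
\[ \|\dd^ih_v\|_{C^0} \leq C_k(1 + a_v)^{(i-\beta)/(k-\beta)}, \qquad 1 \leq i \leq k. \]
In the chain rule for $\dd^kh_{\varphi^1v}$, the only term containing $\dd^kh_v$ is bounded by $C_1\nu^ka_v$. Every other term contains either one derivative of $h_v$ of order less than $k$, or at least two derivatives whose orders add up to at most $k$. In both cases the total exponent of $1 + a_v$ is less than one. Hence, for all large $k$,
\[ a_{\varphi^1v} \leq \tfrac12a_v + C_k'. \]

By expansion, $h$ is smooth on all of $W^u(o)$, and this leaf contains a point $v$ with dense forward orbit. The last inequality bounds $h_{\varphi^tv}$ in every $C^k$ norm, uniformly for $t \geq 0$. By the Arzel\`a--Ascoli theorem, the same bounds hold at every point. So $h$ is uniformly smooth along unstable leaves, and hence along weak unstable leaves. Reversing time gives the same for stable leaves, and Journ\'e's lemma \cite{Jou} shows that $h$ is smooth.
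\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Primes refer to the second flow. We first match the multipliers. Fix a closed orbit. Since $\kappa_i \neq 0$ and $h$ preserves temporal distances, Lemma~\ref{lem:expansion} shows that $\mu_i \in \Lambda'$. So
\[ \mu_i = \prod_j(\mu_j')^{k_{ij}} \]
for a matrix $(k_{ij})$ of non-negative integers. This matrix is non-singular, because the $\mu_i$ are independent. Each of its columns thus has sum at least one, and
\begin{equation} \label{eqn:det}
|\mu_1\cdots\mu_m| \leq |\mu_1'\cdots\mu_m'|,
\end{equation}
with equality only if $(k_{ij})$ is a permutation matrix.

Let $J$ and $J'$ be the infinitesimal unstable Jacobians. By \eqref{eqn:det}, the H\"older function $J - J' \circ h$ has non-negative integral over every closed orbit. By \cite{LT}, it is cohomologous to a non-negative continuous function. On the other hand, Pesin's formula for the first flow and Ruelle's inequality for the second show that its integral against the invariant volume of the first flow is non-positive. It is therefore a coboundary, and \eqref{eqn:det} is an equality. After renumbering, $\mu_i' = \mu_i$.

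The second part of Lemma~\ref{lem:expansion} now applies to both flows, and gives
\[ \kappa_i\,\xi_i(a)\,\eta_i(b) = \kappa_i'\,\xi_i'(h(a))\,\eta_i'(h(b)). \]
Fixing $a$ with all $\xi_i(a) \neq 0$, we see that $\eta_i' \circ h$ is a non-zero multiple of $\eta_i$ for each $i$. So $h$ is a smooth diffeomorphism on $W^u_\loc(o)$, and in the same way on $W^s_\loc(o)$. By Lemma~\ref{lem:oneleaf}, both $h$ and $h^{-1}$ are smooth.

It remains to compare the symplectic forms. On the section $\{t = 0\}$ at a periodic point, write $h^*\omega' = \omega(S\,\cdot,\cdot)$. Both forms are invariant, so
\begin{equation} \label{eqn:commute}
(S \circ P)\,\dd P = \dd P\,S.
\end{equation}
Expand $S = S_0 + S_1 + S_2 + \cdots$ in the coordinates of \eqref{eqn:normal}. The eigenvalues $\mu_i^{\pm1}$ are distinct, so $S_0$ is diagonal. By antisymmetry, it has the same eigenvalue $c_i$ on $s_i$ and on $u_i$. For $i \neq j$, consider the coefficient of $x_iy_j$ in the $(x_i,x_j)$ entry of \eqref{eqn:commute}. The term $S_1$ does not contribute, since $P$ has no quadratic terms, and the two contributions of $S_2$ cancel. This leaves $(c_i - c_j)\mu_ib_{ij} = 0$, so $S_0$ is scalar. Periodic points are dense, hence $h^*\omega' = c\,\omega$ for a continuous invariant function $c$. By transitivity, $c$ is constant.
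\end{proof}

\section{Proof of Theorems~\ref{thm:main1} and~\ref{thm:main2}} \label{sec:main}

Fix $(g,\sigma_0)$ with $n \geq 3$. Let $\mathcal U \subset \Omega^1(M)$ be the open set of $\theta$ for which $(g,\sigma_0 + \dd\theta)$ is Anosov. We first check that Theorem~\ref{thm:smooth} applies to almost all of these systems. The argument is in the spirit of Klingenberg and Takens \cite{KT}, but only the magnetic form is allowed to vary.

\begin{lem} \label{lem:typical}
The set of $\theta \in \mathcal U$ for which $(g,\sigma_0 + \dd\theta)$ is not nondegenerate is negligible.
\end{lem}

\begin{proof}
Closed orbits are hyperbolic, so they come in local families $\gamma_\theta$ depending differentiably on $\theta$. Countably many such families contain all closed orbits for all $\theta \in \mathcal U$. It is enough to treat one family.

\emph{Step 1: the force is not identically zero.} Suppose $Y(\dot\gamma) \equiv 0$ along $\gamma = \gamma_\theta$, so that $\gamma$ is a geodesic of $g$. Suppose also that for every $t$, the derivative of $Y(\dot\gamma(t)) = {\rm D}\dot\gamma/\dd t$ with respect to $\theta$ vanishes in every direction $\dot\theta$. The variation field $\mathsf J$ of $\gamma$ is then a Jacobi field of $g$, and
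\[ \dot Y(\dot\gamma) = -(\nabla_{\mathsf J}Y)(\dot\gamma) - Y({\rm D}\mathsf J/\dd t), \]
where $\dot Y$ is the Lorentz operator of $\dd\dot\theta$. The right hand side lies in a finite dimensional space and the left hand side does not, which is absurd. So some component of some $Y(\dot\gamma(t))$ has non-zero differential. By Lemma~\ref{lem:submersion}, we may discard all $\theta$ with $Y(\dot\gamma) \equiv 0$.

\emph{Step 2: a good arc.} Take a compact interval of times on which $Y(\dot\gamma) \neq 0$. Only finitely many of these times are self-intersections of $\gamma$. Otherwise two branches of $\gamma$ would have the same tangent line and the same curvature vector at some point. Equal velocities would contradict minimality of the period, while opposite velocities give opposite non-zero curvature vectors.

Moreover, $\lambda|_V$ cannot vanish along a subinterval. If it did, then invariance of $\lambda$ and \eqref{eqn:twist} would give $\lambda = \alpha$ there, whereas the Lie derivative of $\alpha$ along $X$ is $\sigma(\dot\gamma,\dd\pi(\cdot)) \neq 0$.

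We can therefore choose an interval $I$ on which $\lambda|_V \neq 0$, and a chart $(t,z) \in I \times \R^m$ of $M$ in which $\gamma(t) = (t,0)$ and which misses the rest of $\gamma$. Choose $o$ with $\pi(o)$ outside this chart. The variations $\dot\theta$ below have compact support in $t$, are cut off away from $z = 0$, and leave $\gamma$ unchanged. Such a variation changes $\omega$ by $\pi^*\dd\dot\theta$. The first variation of the Poincar\'e map is thus the Hamiltonian vector field of $\pm H$, where $H$ is the integral of $\dot\theta$ along the magnetic geodesic up to its first return.

\emph{Step 3: independence.} Take $\dot\theta = \sum a_{kl}(t)z_kz_l\,\dd t + \sum a'_{kl}(t)z_k\,\dd z_l$. The quadratic part of $H$ is
\[ \int\sum_{k,l}\big(a_{kl}z_kz_l + a'_{kl}z_k\dot z_l\big)\,\dd t, \]
a quadratic form on the $2m$-dimensional space of solutions $z(t)$ of the linearized equation. The span of these forms contains $z_k(t)z_l(t)$ and $z_k(t)\dot z_l(t)$ for each $t \in I$, and hence also their derivatives in $t$. As $\ddot z$ is linear in $(z,\dot z)$, the span contains $\dot z_k(t)\dot z_l(t)$, and so it contains every quadratic form. In a symplectic frame, $\theta \mapsto \dd P$ is therefore a submersion to ${\rm Sp}(2m,\R)$. Each relation among the multipliers confines $\dd P$ to a proper algebraic subset. By Lemma~\ref{lem:submersion}, the multipliers are independent outside a negligible set.

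\emph{Step 4: the coefficients.} Near a parameter with independent multipliers, $\kappa_i$ and $b_{ij}$ extend to $C^1$ functions of $\theta$, since their definitions use only finitely many non-resonance conditions. By Lemma~\ref{lem:submersion}, applied to real or imaginary parts, it suffices to show that their differentials are non-zero.

Let $s_i(t), u_i(t) \in \C^m$ be the $z$-components of $\dd\pi\,\dd\varphi^ts_i$ and $\dd\pi\,\dd\varphi^tu_i$. They are non-zero by \eqref{eqn:transverse}. For a real linear form $\ell(z)$, let $U_\ell$ be the vertical lift of the gradient of $\ell$ along $\gamma$. As $\ell$ varies, these vectors fill $V$. Fix $t_1 \in I$ and choose $\ell$ so that $\lambda(U_\ell)$ and all $\ell(s_i)$, $\ell(u_i)$ are non-zero at $t_1$. Let $\chi \geq 0$ be a bump function concentrated near $t_1$.

For $\dot\theta = \chi(t)\ell(z)^3\dd t$, the variation of $X$ is $-3\chi\ell(z)^2U_\ell$, up to terms vanishing to third order on the orbit. The period and $\dd F$ do not change. Variation of constants in \eqref{eqn:kappa} gives
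\[ \dot\kappa_i = -6\int\chi\,\ell(s_i)\,\ell(u_i)\,\lambda(U_\ell)\,\dd t \neq 0. \]
For $\dot\theta = \chi(t)\ell(z)^4\dd t$, the function $H$ vanishes to fourth order, so the $2$-jet of $P$ does not change. For $i \neq j$, the variation of $b_{ij}$ is then a non-zero multiple of the coefficient of $x_iy_ix_jy_j$ in $H$. This coefficient is
\[ 24\int\chi\,\ell(s_i)\,\ell(u_i)\,\ell(s_j)\,\ell(u_j)\,\dd t \neq 0. \qedhere \]
\end{proof}

Now let $h : N \to S_{g'}M'$ be a smooth conjugacy with $h^*\omega' = c\,\omega$, and use it to identify the two unit tangent bundles. Then $N$ carries a second fibration $\pi' : N \to M'$, whose vertical bundle $V'$ is Lagrangian and satisfies \eqref{eqn:transverse}. We call $h$ \emph{aligned} if for every $v \in N$ there is a time $t$ with $V'_t(v) = V(v)$ in $E_v$. The following lemma is the place where $n \geq 3$ is essential.

\begin{lem} \label{lem:aligned}
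If $h$ is aligned, then $h = \dd f \circ \varphi^{t_0}$, where $t_0 \in \R$ and $f : M \to M'$ is a diffeomorphism with $f^*g' = g$ and $f^*\sigma' = \sigma$.
\end{lem}

\begin{proof}
By \eqref{eqn:transverse} and the convergence of $V'_t$ to $E^s$ and $E^u$, the time $t = t(v)$ is unique and bounded. Hence it is continuous. To see that it is smooth near $v_1$, choose non-vanishing local sections $U$ of $V$ and $U'$ of $V'$ such that $U(v_1) = \dd\varphi^{-t(v_1)}U'$ in $E$. The function $\omega(U(v), \dd\varphi^{-t}U'(\varphi^tv))$ vanishes for $t = t(v)$, and its $t$-derivative at $(v_1,t(v_1))$ is non-zero by \eqref{eqn:twist}. So the implicit function theorem applies.

Put $\Theta(v) \coloneqq \varphi^{t(v)}(v)$. The path $s \mapsto V_s(v) = V'_{s + t(\varphi^sv)}(v)$ has non-zero velocity, so $1 + Xt$ never vanishes. Since $Xt$ has mean zero, $1 + Xt > 0$. Thus $\Theta$ is a diffeomorphism which preserves $\omega$ and the oriented orbits, and $\dd\Theta(V)$ is an involutive complement of $\R X$ in $V' \oplus \R X$.

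Write this complement as $\{U + a(U)X : U \in V'\}$. Taking brackets, involutivity gives
\[ a(U_1)[X,U_2] - a(U_2)[X,U_1] \in V' \oplus \R X. \]
By \eqref{eqn:twist}, this means $a(U_1)U_2 = a(U_2)U_1$. Since $m \geq 2$, we get $a = 0$. (This is the classical argument of B\"acklund.) So $h \circ \Theta$ sends fibers to fibers, and covers a diffeomorphism $f$.

Pull back by $f$, so that $M' = M$ and $f$ is the identity. Because oriented orbits go to oriented orbits, $h \circ \Theta(v) = v/|v|_{g'}$ and $|v|_{g'} = 1 + Xt(v)$. Evaluate $(h \circ \Theta)^*\omega' = c\,\omega$ on a pair of vectors, one of which is vertical. The magnetic terms drop out, and the identity says that $|v|_{g'}$ and $c|v|_g$ have the same Hessian on each $T_xM \smallsetminus \{0\}$. Their difference is then linear and even, hence zero. So $Xt = c - 1$, which forces $c = 1$ and $t$ to be constant. Therefore $g' = g$ and $h \circ \Theta$ is the identity. Finally, $\omega' = \omega$ gives $\sigma' = \sigma$.
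\end{proof}

It remains to show that conjugacies which are not aligned exist only for a negligible set of $\theta$. Fix a closed manifold $M'$, a reference metric $\bar g$ on $M'$ with divergence $\bar\delta$, and an embedding $TM' \subset \R^l$. A \emph{configuration} is a pair $(\theta,\bx)$ with $\theta \in \mathcal U$ and $\bx = (g',q,\zeta,h,c)$, where
\begin{itemize}
\item $g'$ is a metric and $q$ is a $1$-form on $M'$, with $\bar\delta g' = 0$ and $\bar\delta q = 0$;
\item $\zeta$ is a $\bar g$-harmonic $2$-form;
\item $h : N \to S_{g'}M' \subset \R^l$ is a smooth diffeomorphism conjugating the flow of $(g,\sigma_0 + \dd\theta)$ to that of $(g',\zeta + \dd q)$, and $h^*\omega' = c\,\omega$.
\end{itemize}
The tuples $\bx$ lie in a fixed vector space, which is a finite sum of spaces of smooth sections and finite dimensional spaces. On this space and on $\Omega^1(M)$, let $\|\cdot\|_s$ denote Sobolev norms defined by fixed Laplacians. Let $\pr_J$ be the projection onto the first $J$ eigenvectors.

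\begin{lem} \label{lem:estimate}
Let $(\theta,\bx)$ be a configuration which is not aligned, and let $\mathcal D_0 \subset \Omega^1(M)$ be a dense set. There are positive integers $J,k,C$, and a subspace $L$ of dimension $J+1$ spanned by elements of $\mathcal D_0$, with the following property. If $(\theta + \dot\theta, \bx + \dot\bx)$ is a configuration and $\|(\dot\theta,\dot\bx)\|_k \leq 1/C$, then
\begin{equation} \label{eqn:estimate}
\|w\|_0 \leq C\big(\|\dot\theta - w\|_k + \|\pr_J\dot\bx\|_0\big) \qquad \text{for all } w \in L.
\end{equation}
\end{lem}

\begin{proof}
Here $\dot\theta$ and $\dot\bx = (\dot g,\dot q,\dot\zeta,\dot h,\dot c)$ are finite differences, and all constants may depend on $(\theta,\bx)$. We write $\mathcal Q$ for a quadratic Taylor remainder. This means that for each $s$ there are $k$ and $C$ such that $\|\mathcal Q\|_s \leq C\|(\dot\theta,\dot\bx)\|_k^2$ whenever $\|(\dot\theta,\dot\bx)\|_k \leq 1/C$. The estimates below hold under smallness conditions of this kind. We identify $S_{g'}M'$ with $N$ by $h$, and write $v' \coloneqq h(v)$.

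\emph{Step 1: linearization.} Transport the perturbed system on $M'$ to $S_{g'}M' = N$ by radial projection. Call its generator $\widehat X$ and its $2$-form $\widehat\omega$. Then
\[ \widehat\omega = c\,\omega + \dd(\pi'^*\dot q - \dot\alpha) + \pi'^*\dot\zeta + \mathcal Q, \qquad \dot\alpha \coloneqq \dot g(v',\dd\pi'(\cdot)) - \tfrac12\dot g(v',v')\,\alpha'. \]
The perturbed conjugacy becomes a diffeomorphism of $N$ near the identity, which we write as $\psi = \exp Z$ for a vector field $Z$. Up to $\mathcal Q$, the field $Z$ is a pointwise linear function of $\dot h$, and $\dot h$ is a pointwise linear function of $Z$ and $\dot g(v',v')$.

The map $\psi$ sends the generator for $\theta + \dot\theta$ to $\widehat X$. So, up to $\mathcal Q$, the bracket $[X,Z]$ is a first order linear differential expression in $(\dot\theta,\dot g,\dot q,\dot\zeta)$. Lemma~\ref{lem:vector} gives, for some $k$,
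\begin{equation} \label{eqn:step1}
\|\dot\bx\|_0 \leq C\big(\|(\dot\theta,\dot g,\dot q)\|_{C^2} + \|\dot\bx\|_{-1} + \|(\dot\theta,\dot\bx)\|_k^2\big).
\end{equation}

We also have $\psi^*\widehat\omega = (c + \dot c)(\omega + \pi^*\dd\dot\theta)$. Hence the $1$-form
\[ \beta \coloneqq c\,\iota_Z\omega + \pi'^*\dot q - \dot\alpha - c\,\pi^*\dot\theta \]
satisfies $\dd\beta = \dot c\,\omega - \pi'^*\dot\zeta + \mathcal Q$. By the Hodge decomposition on $N$, we can write $\beta = \dd u + \beta_0$ with $\|\beta_0\|_s \leq C_s(\|\dd\beta\|_s + \|\beta\|_{-1})$. Define functions on $N$ by
\[ A\dot\theta \coloneqq c\,\dot\theta(v), \qquad A'(\dot g,\dot q) \coloneqq \dot q(v') - \tfrac12\dot g(v',v'), \qquad r \coloneqq \beta_0(X). \]
Evaluating $\beta$ on $X$ and using $\Pi X = 0$, we obtain
\begin{equation} \label{eqn:linear}
\Pi A'(\dot g,\dot q) = \Pi A\dot\theta + \Pi r.
\end{equation}
Since $\dot c$ and $\dot\zeta$ lie in finite dimensional spaces, for each $s$ there is $k$ such that
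\begin{equation} \label{eqn:r}
\|r\|_s \leq C\big(\|\dot\theta\|_0 + \|\dot\bx\|_{-1} + \|(\dot\theta,\dot\bx)\|_k^2\big).
\end{equation}

\emph{Step 2: control of the second system.} Apply Lemma~\ref{lem:Pi} to the fibration $\pi'$. The operator $A'^*\Pi A'$ is pseudodifferential of order $-1$. Its principal symbol at $\xi$ is a positive multiple of the quadratic form
\[ \int_{v' \in \ker\xi,\ |v'| = 1}\big|\dot q(v') - \tfrac12\dot g(v',v')\big|^2\,\dd v'. \]
By parity, this form vanishes only if both $\dot q$ and $\dot g$ vanish on $\ker\xi$. If the symbol of $\bar\delta$ annihilates them too, then both are zero. As $\bar\delta\dot g = 0$ and $\bar\delta\dot q = 0$, the elliptic estimate gives
\[ \|(\dot g,\dot q)\|_s \leq C\big(\|A'^*\Pi A'(\dot g,\dot q)\|_{s+1} + \|(\dot g,\dot q)\|_{-1}\big). \]
Take $s$ large enough to control the $C^2$ norm. The operator $A'^*\Pi$ is continuous on smooth functions, so \eqref{eqn:step1}, \eqref{eqn:linear}, and \eqref{eqn:r} give an integer $k_1$ with
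\[ \|\dot\bx\|_0 \leq C\big(\|\dot\theta\|_{k_1} + \|\dot\bx\|_{-1} + \|(\dot\theta,\dot\bx)\|_{k_1}^2\big). \]
For any $\epsilon > 0$ there is $J$ such that $\|\dot\bx\|_{-1} \leq \epsilon\|\dot\bx\|_0 + \|\pr_J\dot\bx\|_0$. We also have $\|\cdot\|_k^2 \leq \|\cdot\|_0\|\cdot\|_{2k}$. So, for $J$ large and $\|(\dot\theta,\dot\bx)\|_{2k_1}$ small,
\begin{equation} \label{eqn:step2}
\|\dot\bx\|_0 \leq C\big(\|\dot\theta\|_{k_1} + \|\pr_J\dot\bx\|_0\big).
\end{equation}

\emph{Step 3: a covector which the second system does not see.} Choose $v_0$ such that $V(v_0) \neq V'_t(v_0)$ for all $t$. The intersections $V(v_0) \cap V'_t(v_0)$ are proper subspaces of $V(v_0)$, and only countably many of them are non-zero. Hence $V(v_0)$ contains a vector whose orbit under $\dd\varphi^t$ never meets $V'$.

The same is true on a conic neighborhood of this vector in $E$. Indeed, the vector lies outside $E^s \cup E^u$. So the directions of all nearby orbits approach $E^u$ and $E^s$ uniformly as $t \to \pm\infty$, and these bundles are transverse to $V'$.

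As a covector, the chosen vector is $\pi^*\xi_0$, where $\xi_0 \in T^*M$ is non-zero and $\xi_0(v_0) = 0$. Let $\chi \geq 0$ be a bump function on $N$ concentrated near $v_0$. Let $B_0$ be a pseudodifferential operator of order zero on $M$, elliptic at $\xi_0$ and microsupported in a small cone about it. Put
\[ B \coloneqq B_0\,\pi_*\chi\,\Pi. \]
By \eqref{eqn:WF}, \eqref{eqn:transverse}, and the choice of $\xi_0$, the operator $BA'$ is smoothing. By Lemma~\ref{lem:Pi}, the operator $BA$ is pseudodifferential of order $-1$, and its principal symbol at $\xi_0$ is non-zero on the covector $g(v_0,\cdot)$.

From \eqref{eqn:linear} we get $BA\dot\theta = BA'(\dot g,\dot q) - Br$. We estimate the right hand side using the continuity of $B$ on smooth functions, \eqref{eqn:r}, interpolation, and \eqref{eqn:step2}. This gives $k_2 > k_1$ and $C_0$ such that
\begin{equation} \label{eqn:step3}
\|BA\dot\theta\|_{k_1+2} \leq C_0\big(\|\dot\theta\|_{k_1} + \|\pr_J\dot\bx\|_0\big)
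\end{equation}
whenever $\|(\dot\theta,\dot\bx)\|_{k_2}$ is small.

\emph{Step 4: the subspace $L$.} Inequality \eqref{eqn:step3} gains two derivatives, while $BA$ gains only one. Let $\phi$ be a function with $\dd\phi = \xi_0$ at $\pi(v_0)$. Take $J+1$ non-zero $1$-forms $a_i$ with disjoint supports near $\pi(v_0)$, whose directions are close to that of $g(v_0,\cdot)$. On the span of the forms $\cos(R\phi)\,a_i$, the ratio $\|BAw\|_{k_1+2}/\|w\|_{k_1}$ tends to infinity uniformly as $R \to \infty$. Fix a large $R$ and approximate these forms by elements of $\mathcal D_0$. We obtain a subspace $L$ of dimension $J+1$ on which $\|BAw\|_{k_1+2} \geq 2C_0\|w\|_{k_1}$. For $w \in L$, inequality \eqref{eqn:step3} then yields
\[ 2C_0\|w\|_{k_1} \leq C_0\|w\|_{k_1} + C\|\dot\theta - w\|_{k_1+1} + C_0\|\pr_J\dot\bx\|_0, \]
which implies \eqref{eqn:estimate}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
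Fix $(M',\bar g)$. We claim that the set of $\theta$ which occur in a non-aligned configuration is negligible.

Let $\mathcal D$ be a dense subspace, and choose a countable dense set $\mathcal D_0 \subset \mathcal D$. Lemma~\ref{lem:estimate} assigns to each non-aligned configuration data $(J,k,C,L)$ from a countable set. By separability, we can split these configurations into countably many classes $\mathcal S$, on each of which the data are constant and the $\|\cdot\|_k$-diameter is at most $1/C$. Then \eqref{eqn:estimate} applies to any two members of $\mathcal S$.

Let $\mathcal N_{\mathcal S}$ be the closure of the set of $\theta$ occurring in $\mathcal S$. For each $\theta \in \mathcal N_{\mathcal S}$, choose $(\theta_i,\bx_i) \in \mathcal S$ with $\theta_i \to \theta$. After passing to a subsequence, $\pr_J\bx_i$ converges to a point $p(\theta) \in \R^J$. If $\theta,\tilde\theta \in \mathcal N_{\mathcal S}$ differ by an element $w$ of $L$, then passing to the limit in \eqref{eqn:estimate} gives
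\[ \|\theta - \tilde\theta\|_0 \leq C\,|p(\theta) - p(\tilde\theta)|. \]
The intersection of $\mathcal N_{\mathcal S}$ with any translate of $L$ is thus a Lipschitz image of a subset of $\R^J$. It has measure zero, because $\dim L = J+1$. This proves the claim.

There are countably many closed manifolds $M'$ up to diffeomorphism. By the slice theorem \cite{Ebi}, every smooth metric sufficiently close to $\bar g$ has a pullback, by a smooth diffeomorphism, which is annihilated by $\bar\delta$. So countably many reference metrics on each $M'$ suffice to put every metric in this gauge. Let $\mathcal N$ be the union of the negligible sets given by the claim for these pairs $(M',\bar g)$, together with the set in Lemma~\ref{lem:typical}.

Let $\theta \notin \mathcal N$, and let $h$ be as in the statement. By Theorem~\ref{thm:smooth}, $h$ is smooth and $h^*\omega' = c\,\omega$. After pulling back by a diffeomorphism of $M'$ and taking the Hodge decomposition of $\sigma'$, we obtain a configuration for one of our pairs $(M',\bar g)$. It is aligned, because $\theta \notin \mathcal N$. Lemma~\ref{lem:aligned} completes the proof.
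\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Apply Theorem~\ref{thm:main2} to the conjugacy given by Lemma~\ref{lem:conjugacy}. The resulting diffeomorphism $f$ has a lift which commutes with deck transformations. Since $\widetilde M$ is contractible, $f$ is homotopic to the identity.
\end{proof}

Corollary~\ref{cor:main} is the case $\sigma_0 = 0$, since the Anosov property is open.

\section{Examples} \label{sec:examples}

We first give a concrete source of rigid systems. Let $(g,\sigma_0)$ be Anosov, with $n \geq 3$. Let $(\theta_j)$ be an orthonormal basis of $1$-forms which are eigenforms of the Hodge Laplacian, with eigenvalues $\nu_j$. Take independent standard Gaussian variables $a_j$, and set
\[ \theta \coloneqq \epsilon\sum_je^{-\nu_j}a_j\theta_j. \]
The law of $\theta$ is a Gaussian measure of full support on $\Omega^1(M)$. The probability that $(g,\sigma_0 + \dd\theta)$ is Anosov tends to one as $\epsilon \to 0$. On this event, the system is almost surely determined by its marked length spectrum. If $g$ and $\sigma_0$ are real analytic, then so is $\theta$, almost surely. Thus the rigidity in Theorem~\ref{thm:main1} does not come from a lack of analyticity.

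Next, we show that the exceptional set cannot be removed, by transplanting the example of \cite[Lemma 4.1]{ADMT}. Let $(M,g)$ be a closed complex hyperbolic manifold of complex dimension at least two, with holomorphic sectional curvature $-1$ and K\"ahler form $\Omega$. For $0 < |b| < 1$, the flow of $(g,b\,\Omega)$ is smoothly conjugate to a constant rescaling of the geodesic flow \cite{Ada}, so it is Anosov. Each lifted magnetic geodesic lies in a complex line, where it is a curve of constant geodesic curvature $b$. The closed magnetic geodesic in a free homotopy class is therefore equidistant from the closed geodesic, and longer by the factor $(1-b^2)^{-1/2}$. Hence
\[ \MLS(g,b\,\Omega) = \MLS\big((1-b^2)^{-1}g,\,0\big), \]
although the two metrics have different volumes. For $\sigma_0 = b\,\Omega$, the set $\mathcal N$ in Theorem~\ref{thm:main1} must contain $\theta = 0$.

\end{document}
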